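# Brownian motion of a heavy particle in the one-dimensional ideal gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** A particle of fixed mass $M>1$ collides elastically with an infinite equilibrium gas of unit masses on the line. We prove that its rescaled trajectory converges to Brownian motion for every rational $M>1$, and for all $M>1$ outside a set of Hausdorff dimension zero. We also prove that the equilibrium dynamics is ergodic for every $M>1$. The dynamics is deterministic, all recollisions are retained, and no parameter is rescaled with time.

## 1. Introduction

A *tagged particle* of mass $M$ moves on $\mathbb R$ among infinitely many *atoms* of mass $1$. All particles are points, move freely between collisions, and collide elastically. The tagged particle starts at $0$ with an $N(0,1/M)$ velocity. Independently, the atoms form a unit-rate Poisson process with independent $N(0,1)$ velocities. Let $Q(t)$ and $V(t)$ be the position and velocity of the tagged particle. This is the one-dimensional Rayleigh gas. The basic question is whether $Q$ converges to Brownian motion under diffusive scaling.

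### Previous results

When the particles are identical, a collision only exchanges labels, and the tagged particle is an order statistic of independent trajectories. This underlies the limit theorems of Harris [7], Spitzer [14], Dürr, Goldstein and Lebowitz [4], and Swanson [15]. In particular, Spitzer proved the Brownian limit for $M=1$, with variance $\sqrt{2/\pi}$.

For $M\ne1$ there is no such representation. The best known result for fixed $M$ is due to Sinai and Soloveichik [13] and Szász and Tóth [16]:

$$\sqrt{\pi/8}\le\liminf_{t\to\infty}\frac{EQ(t)^2}{t}\le\limsup_{t\to\infty}\frac{EQ(t)^2}{t}\le\sqrt{2/\pi}.\tag{1.1}$$

Limit theorems are known when the mass grows with the time scale $T$. Holley [8] obtained an Ornstein–Uhlenbeck limit for $M$ proportional to $T$. Szász and Tóth [17] obtained a Brownian limit for $T^{1/2+\varepsilon}\ll M\ll T$. There are also ergodic theorems and central limit theorems for systems in which the tagged particle is confined [3, 6].

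To my knowledge, neither a central limit theorem nor the existence of the limit in (1.1) was known for any fixed $M\neq1$. An early numerical study even reported a non-Gaussian limit [9]. See [1] for a survey.

### New results

Throughout, $M>1$ and $\alpha=(M-1)/(M+1)\in(0,1)$. We use the following arithmetic condition.

**(D)** There is $a_0\ge1$ such that $|p(\alpha)|\ge\exp(-a_0k^{a_0})$ for every $k\ge1$ and every monic integer polynomial $p$ of degree $k$ whose coefficients are at most $3^k$ in absolute value.

Every rational $M>1$ satisfies (D). Indeed, if $\alpha$ has reduced denominator $q>1$, then $p(\alpha)\ne0$, so $|p(\alpha)|\ge q^{-k}$.

Suppose (D) fails and $\alpha$ is not one of the countably many algebraic integers. Then for infinitely many $k$ some such $p$ has $|p(\alpha)|<e^{-k^4}$. For these $k$, the number $\alpha$ is within $e^{-k^3}$ of one of at most $k3^{k(k+1)}$ roots. Hence the masses violating (D) form a set of Hausdorff dimension zero.

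**Theorem 1.** *Let $M>1$ satisfy (D). There are $\sigma_M^2\in[\sqrt{\pi/8},\sqrt{2/\pi}]$ and $c,\gamma>0$ such that*

$$EQ(t)^2/t=\sigma_M^2+O\big(e^{-c(\log t)^\gamma}\big)\qquad(t\to\infty).$$

*As $T\to\infty$, the process $(T^{-1/2}Q(Tt))_{t\ge0}$ converges in law in $C[0,\infty)$ to Brownian motion with variance $\sigma_M^2$.*

**Theorem 2.** *For every $M>1$, the equilibrium flow seen from the tagged particle is ergodic.*

We do not treat $M<1$, and we do not compute $\sigma_M$. Condition (D) is used only in Proposition 6.1.

### Outline

The past affects the future through atoms that can be hit in both. There are such atoms at every dyadic scale of small velocities. We show that together they have little influence on the expected future displacement.

- Section 4 proves that a function which is almost invariant under the flow, and ignores distant atoms of speed greater than $1$, hardly depends on the nearby atoms.
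- A very slow atom is first met at an exceptional time. Section 5 shows that rare local events remain rare at such times.
- Section 6 shows that the nearly singular law created by such a collision is smoothed once another atom escapes.

These facts give a resolvent estimate. Theorem 1 then follows by martingale approximation, in the manner of Kipnis–Varadhan [10] and Maxwell–Woodroofe [12].

## 2. Preliminaries

By relabelling, we let atoms pass through each other. Each atom stays on its own side of the tagged particle, so we speak of left and right atoms.

A state is $s=(V,\omega)$, where $\omega$ is the set of atoms $z=(x,v)$. Positions are measured from the tagged particle, and velocities in the fixed frame. Under $P$, the set $\omega$ is Poisson with intensity $d\mu=\varphi(v)\,dx\,dv$, where $\varphi$ is the standard normal density.

We use the following standard facts [13, 16]. Almost surely the dynamics exists for all times, with finitely many collisions in bounded time, all binary. It defines a flow $\Phi_t$ that preserves $P$. Its law is symmetric under spatial reflection and under time reversal.

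Write $\|\cdot\|$ for the $L^2$ norm, $s+z$ for the state with the atom $z$ added, and $D_zG(s)=G(s+z)-G(s)$. We use Mecke's formula and the Poisson Poincaré inequality [11]:

$$\int EG(s+z,z)\,d\mu=E\sum_{z\in\omega}G(s,z),\qquad E\operatorname{Var}(G\mid V,\omega\setminus A)\le\int_AE(D_zG)^2\,d\mu .$$

### Collisions

A collision acts on velocities by the linear involution

$$V'=\alpha V+(1-\alpha)v,\qquad v'=V+\alpha(V-v).\tag{2.1}$$

In particular $v'-V'=V-v$.

**Lemma 2.1.**

*(a) Velocities of right atoms increase, and those of left atoms decrease. The velocity $V(t)$ is at most the maximum of $V(0)$ and the initial velocities of the left atoms that collide in $[0,t]$. The reflected lower bound also holds. While $|V|\le w$, an atom of initial speed at most $w$ has speed at most $3w$.*

*(b) If only $n$ atoms collide during a time interval, it contains at most $n^3$ collisions.*

*(c) To each word $i_1\dots i_k$ in the atoms, with no two equal neighbours, there corresponds a linear form with the following property. If these atoms collide consecutively in this order, the velocity of $i_1$ before the first collision equals the form evaluated at the velocities after the last. The coefficient of each atom in the word is $-p(\alpha)$, where $p$ is a monic integer polynomial of some degree $j\in[1,k]$ with coefficients bounded by $3^j$.*

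*Proof.* Part (a) follows from (2.1) by induction, since $V'$ lies between $V$ and $v$.

(b) Split the collisions into maximal runs on the same side. During a run on the right, $V$ decreases, and each atom leaves with a velocity exceeding that of the tagged particle. So no atom occurs twice in a run. The same holds on the left.

Suppose a left atom $j$ and a right atom $i$ collide consecutively, in either order. Let $a$ be the tagged velocity in between. Before these collisions $v_j>a>v_i$, and afterwards $v_j<a<v_i$. By (a), this happens at most once for each pair. Thus there are at most $1+\lfloor n^2/4\rfloor\le n^2$ runs.

(c) At a collision with atom $i$, we have $c_0V+c_iv_i=c_0'V'+c_i'v_i'$, where

$$c_0'=c_i+\alpha(c_0+c_i),\qquad c_i'=c_0-\alpha(c_0+c_i).$$

Start with $c_{i_1}=1$ and all other coefficients zero. By induction, after $j$ collisions $c_0$ and $-c_{i_j}$ are monic of degree $j$ in $\alpha$, and all other coefficients have smaller degree. The largest $\ell^1$ norm of these polynomials at most triples at each step. ∎

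The next lemma is a quantitative form of the particle balance used in [13, 16].

**Lemma 2.2.** *For $t,r>0$, we have $P(\sup_{[-t,t]}|Q|\ge r)\le C\exp(-cr^2/(t+r))$.*

*Proof.* By symmetry and dyadic summation, it suffices to bound the probability that $b=\max_{[0,t]}Q=\max_{[0,t]}|Q|$ lies in $[r,2r)$, for $r\ge8$. Let the maximum be attained at time $\tau$.

For $\rho\le t$, let $N(\rho)$ count the initial atoms with $v<0$ and $0<x<r-v\rho$. For $0\le j\le7$, let $N_j(\rho)$ count the atoms of $\Phi_ts$ with

$$v>0,\qquad jr/2-v\rho\le x-vt\le(j+1)r/2 .$$

Each of these nine processes has independent Poisson increments. The mean of $N(\rho)$ is $r/2+\rho/\sqrt{2\pi}$, and that of $N_j(\rho)$ is $r/4+\rho/\sqrt{2\pi}$.

The atoms counted by $N(\tau)$ collide before $\tau$, at positions at most $b$. At time $\tau$ they are at positions at least $b$. So, except for at most one that collides at $\tau$ itself, they then have positive velocities almost surely, and do not collide again before $t$. In $\Phi_ts$ they satisfy

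$$x-vt\le b-Q(t)\le x-v(t-\tau).$$

Since $b-Q(t)\in[0,4r)$, we get $N(\tau)\le1+\max_jN_j(\tau)$. Hence one of the nine processes deviates from its mean by at least $r/16$ before time $t$. Doob's inequality for the exponential Poisson martingales finishes the proof. ∎

### Conventions

Let $T$ be large, and put

$$\lambda=1/T,\qquad K=\lceil\log^2T\rceil,\qquad R=K^4 .$$

We write $X\lesssim Y$ if $X\le K^CY$ for large $T$, where $C$ depends only on $M$. A quantity is *negligible*, written $o_*$, if it is $O(T^{-p})$ for every $p$, uniformly in the auxiliary parameters. An event is *typical* if its complement has negligible probability.

Apply Lemma 2.2 with $t=2^jK/a^2$ and $r=2^{j-1}K/a$, for $j\ge0$ and dyadic $a$. This shows that the following event is typical:

$$|Q(t)|<K/a+a|t|\qquad\text{for all }t\in\mathbb R,\ a\in[1/T,1].\tag{C}$$

Call a state *tame* if:

- $|V|\le K$;
- the atoms with $|x|\le T$ have speed at most $K$, and there are at most $K$ of them in each unit interval;
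- all other atoms satisfy $|v|\le|x|^{1/2}$.

Tame states are typical. Let $s$ be tame and $1\le t\le K^2$. By Lemma 2.1(a), $|V|\le K$ on $[-t,t]$, and only atoms starting in $|x|\le2Kt$ collide during this time. These atoms, and their free trajectories, stay within distance $6Kt$ of the tagged particle.

If $\mu(A)\le T^C$ and $\mathcal A$ is typical, then $\int_AP(s+z\notin\mathcal A)\,d\mu=E[\omega(A);\mathcal A^c]$ is negligible. We may therefore also assume typical properties of $s+z$ under such integrals.

## 3. Conditioning

We sometimes add a passive *marker* of fixed velocity $b$. Its position $y$, relative to the tagged particle, is uniform on $\mathbb R/2T\mathbb Z$ and independent of $s$. The flow sends $y$ to $y+bt-Q(t)$ and still preserves the measure.

The *environment* is $\xi=(\omega,y)$. Let $\theta_{x,t}$ move the environment freely for time $t$ and then subtract $x$ from all positions. These maps form a measure-preserving group. Put $\theta_x=\theta_{x,0}$.

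Define the following sets of atoms:

$$\Sigma=\{|v|\le1/T\}\cup\{|x|(|v|\wedge1)\le K\},\qquad Z=\{|x|>K,\ |v|>1\},$$

$$\mathrm{In}=\Sigma^c\cap\{xv<0\},\qquad\mathrm{Out}=\Sigma^c\cap\{xv>0\}.$$

Note that $Z\subset\Sigma^c$. Let $\Pi_\Sigma$ integrate out the atoms outside $\Sigma$. Let $\Pi$ integrate out the atoms in $\mathrm{Out}\cup Z$.

**Lemma 3.1.** *Let $F$ be a bounded function of $y$ and $(Q(r))_{r\ge0}$, and let $G$ be bounded.*

*(a) If $G$ is a function of $(Q(r))_{r\le0}$, then $E[G(F-\Pi_\Sigma F)]=o_*\|F\|_\infty\|G\|_\infty$.*

*(b) Let $t\ge4K$. Suppose $G$ is a function of $y$, the path $(Q(r))_{r\le t}$, and the initial atoms in $Z^c\cup\{|x|\le t/4\}$. Then $E[G\cdot(F-\Pi F)\circ\Phi_t]=o_*\|F\|_\infty\|G\|_\infty$.*

*Proof.* On (C), atoms in Out do not collide at positive times, and atoms in In do not collide at negative times. So $F$ agrees on (C) with a bounded function that ignores Out. In case (a), $G$ agrees on (C) with a bounded function that ignores In. These two functions are conditionally independent given $V$, $y$ and $\omega\cap\Sigma$. This proves (a).

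For (b), consider $G\circ\Phi_{-t}$. On (C), an atom in $Z\cap\mathrm{In}$ does not affect the past. Taking $a=1/2$ in (C), its distance from the tagged particle at time $-t$ exceeds

$$K+t-(2K+t/2)\ge t/4\ge K.$$

Thus $G\circ\Phi_{-t}$ agrees on (C) with a function that ignores $Z\cap\mathrm{In}$. Now use stationarity, and conditional independence given $V$, $y$ and the atoms outside $\mathrm{Out}\cup Z$. ∎

## 4. A Poincaré inequality for almost invariant functions

**Proposition 4.1.** *Let $f(V,\xi)$ satisfy $|f|\le K$ and not depend on the atoms in $Z$. Put*

$$\mathcal E=\mathcal E(f)=T^{-10}+\sup_{|t|\le1}\|f\circ\Phi_t-f\|^2 .$$

*Then*

$$\|f\circ\theta_x-f\|^2\lesssim(1+x^2)\mathcal E\qquad(x\in\mathbb R).\tag{4.1}$$

*Moreover, there is $f_*$ with $|f_*|\le K$, depending only on $y$ and the atoms with $|x|>R$, such that*

$$\|f-f_*\|^2+\|\operatorname{osc}f_*\|^2\lesssim\mathcal E,\qquad\text{where }\operatorname{osc}f_*=\sup_{|x|\le R}|f_*\circ\theta_x-f_*|.\tag{4.2}$$

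*If $f$ does not depend on $y$, neither does $f_*$.*

*Proof.* Put

$$W=\sqrt{20\log K},\quad\beta=\frac{\alpha}{1-\alpha},\quad\Lambda=(3+3/\beta)W,\quad\Lambda'=(5+4\beta)\Lambda .$$

The Gaussian densities of $V$ and $v$ are at least $K^{-C}$ on $[-\Lambda',\Lambda']$.

Call an atom *fast* if $|v|>W$. The mean number $\nu$ of fast atoms in $|x|\le R$ tends to $0$, so typically there are at most $\log T$ of them. Let $\xi^\circ$ be $\xi$ with all fast atoms deleted. Let $E^\circ$ denote expectation over an environment with the law of $\xi^\circ$.

**Step 1: removing fast atoms.** We claim that

$$E\big[(f(V,\xi)-f(V,\xi^\circ))^2;\,|V|\le W\big]\lesssim\mathcal E.\tag{4.3}$$

Let $d=|f\circ\Phi_K-f|+|f\circ\Phi_{-K}-f|$, so that $\|d\|^2\lesssim\mathcal E$. Suppose $s$ is tame, satisfies (C), and has $|V|\le W$. Let $z=(x,v)$ be fast, and faster than every atom of $s$ in $|x|\le R$.

If $xv>0$, then by Lemma 2.1(a) the atom $z$ is not hit during $[0,K]$. By (C), it lies in $Z$ at time $K$. Hence $f(\Phi_K(s+z))=f(\Phi_Ks)$. If $xv<0$, the same holds at time $-K$. In both cases

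$$|D_zf(s)|\le d(s+z)+d(s).$$

Now remove the fast atoms in $|x|\le R$ one at a time, in decreasing order of speed. The other fast atoms lie in $Z$ and do not affect $f$. By iterating Mecke's formula,

$$E\sum_SG(s-S)=e^\nu EG\qquad(G\ge0),$$

where $S$ ranges over the subsets of the fast atoms in $|x|\le R$. In particular, typically all intermediate states are tame and satisfy (C). By Cauchy–Schwarz, the left side of (4.3) is at most $4e^\nu\|d\|^2\log T+o_*$.

**Step 2: estimates at collisions.** Define

$$F^\pm=\int_K^{K+1}f\circ\Phi_{\pm t}\,dt,\qquad\delta=|F^+-F^-| .$$

Along trajectories $F^+$ is Lipschitz, with derivative $\dot F^+=f\circ\Phi_{K+1}-f\circ\Phi_K$. The squared norms of $\delta$, $F^+-f$ and $\dot F^+$ are $\lesssim\mathcal E$.

Write $\mathbf c=(V,v,\xi)$ for the state at a collision with incoming velocities $V,v$ and remaining environment $\xi$. If $\varphi_M$ is the density of $V$, then

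$$\iint|V-v|\,\varphi_M(V)\varphi(v)\,E\delta(\mathbf c)^2\,dV\,dv\le E\sum_{\text{collisions in }[0,1]}\delta(\mathbf c)^2 .$$

To see this, count the first collision of each atom in $[0,\varepsilon]$ by Mecke's formula. Change variables from the atom's position to the collision time, divide by $\varepsilon$, and let $\varepsilon\downarrow0$, using stationarity.

At all times in $[0,1]$, the value of $\delta$ is at most

$$\int_{-K-1}^{K+1}|f\circ\Phi_1-f|\circ\Phi_t\,dt.$$

By Lemma 2.1(b), the number of collisions in $[0,1]$ is $\lesssim1$ for tame states. By Lemmas 2.1(b) and 2.2, this number has all moments. So the expected sum over collisions is $\lesssim\mathcal E$.

With probability at least $1/2$, independently of $\xi^\circ$, no free trajectory of a fast atom of $\xi$ enters $|x|\le2K^2$ during $|t|\le K+1$. On this event, for $|V|,|v|\le\Lambda'$, none of the functions above changes when $\xi$ is replaced by $\xi^\circ$. Therefore, with all velocity integrals over $[-\Lambda',\Lambda']$,

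$$\int E^\circ\big[\delta^2+(F^+-f)^2+(\dot F^+)^2\big](V,\xi)\,dV+\iint|V-v|\,E^\circ\delta(\mathbf c)^2\,dV\,dv\lesssim\mathcal E.\tag{4.4}$$

If $\xi$ has no fast atoms and $|V-v|\ge1$, we also have two exact identities.

- **(F+)** $F^+(\mathbf c)=F^+(V',\xi)$ if the atom is on the right and $v'\ge W+1$, or on the left and $v'\le-W-1$.
- **(F−)** $F^-(\mathbf c)=F^-(V,\xi)$ if the atom is on the left and $v\ge W+1$, or on the right and $v\le-W-1$.

In the first case of (F+), Lemma 2.1(a) bounds all later tagged velocities by $\max(V',W)\le v'-1$. So the atom is never hit again, and it lies in $Z$ after time $K$. The other cases follow by symmetry.

**Step 3: changing $V$.** Take $V\in[-2\Lambda,W]$ and $V'\in[\Lambda,2\Lambda]$. The change from $V$ to $V'$ is produced by a left atom with

$$v=V'+\beta(V'-V)\ge W+1,\qquad v'=V-\beta(V'-V)\le-W-1 .$$

By (F+) and (F−),

$$|F^+(V',\xi)-F^+(V,\xi)|\le\delta(\mathbf c)+\delta(V,\xi).$$

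The reflected argument compares $V\in[-W,2\Lambda]$ with $V'\in[-2\Lambda,-\Lambda]$. Let $g(\xi)$ be the average of $F^+(V,\xi^\circ)$ over $V\in[\Lambda,2\Lambda]$. Then (4.4) gives

$$\int_{-2\Lambda}^{2\Lambda}E^\circ(F^+(V,\xi)-g(\xi))^2\,dV\lesssim\mathcal E.\tag{4.5}$$

**Step 4: moving through the atoms.** For $V\in[\Lambda,2\Lambda]$ and $\xi$ without fast atoms, put

$$\psi(t)=F^+(V,\theta_{Vt,t}\xi),\qquad0\le t\le1.$$

This describes a fictitious straight flight through the atoms. Between crossings it is a true trajectory, so $\psi'=\dot F^+$ there.

Consider the crossing, at time $t$, of an atom of velocity $v$. Let $\zeta$ be the remaining environment, and let $V',v'$ be given by (2.1). Then $v'>V\ge W+1$ and $|V'|\le2\Lambda$. Just before the crossing, the collision $(V,v,\zeta)$ is about to occur. By (F+),

$$\psi(t-)=F^+(V',\zeta).\tag{4.6}$$

Just after the crossing, the atom is on the left. Since (2.1) is an involution, this is the outgoing state of the collision $\mathbf c'=(V',v',\zeta)$. Thus $\psi(t+)=F^+(\mathbf c')$, and (F−) gives $F^-(\mathbf c')=F^-(V',\zeta)$. Hence

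$$|\psi(t+)-\psi(t-)|\le\delta(\mathbf c')+\delta(V',\zeta).$$

By Mecke's formula, crossings have intensity $(V-v)\varphi(v)\,dv\,dt$, and $\zeta$ has the law of $\xi^\circ$. The map $(V,v)\mapsto(V',v')$ preserves area and relative speed. Let $\mathcal N$ be the typical event that $[0,3\Lambda]$ contains at most $K$ atoms. On $\mathcal N$ there are at most $K$ crossings. So Cauchy–Schwarz and (4.4) give

$$\int_\Lambda^{2\Lambda}E^\circ\Big[\sup_{t\le1}|\psi(t)-\psi(0)|^2;\,\mathcal N\Big]dV\lesssim\mathcal E.\tag{4.7}$$

For $p\in\mathbb R^2$, let $n(p)=\|g\circ\theta_p-g\|$. The points $(Vt,t)$ with $V\in[\Lambda,2\Lambda]$ and $t\in[1/2,1]$ cover a disc of radius $1/8$. By (4.5) and (4.7), the integral of $n^2$ over this disc is $\lesssim\mathcal E$.

Average the inequality $n(p)\le n(p+q)+n(q)$ over $q$ in the concentric disc of radius $1/16$. This gives $n(p)^2\lesssim\mathcal E$ for $|p|\le1/16$. By subadditivity,

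$$\|g\circ\theta_{x,t}-g\|^2\lesssim(1+x^2+t^2)\mathcal E.\tag{4.8}$$

**Step 5: removing the other nearby atoms.** Let $z=(x,v)\in[0,1]\times[-W,W]$ and $V\in[\Lambda,2\Lambda]$. The straight flight in $\xi+z$ reaches $z$ at time $t=x/(V-v)<1$. Put $\theta=\theta_{Vt,t}$. By (4.6), $\psi(t-)=F^+(V',\theta\xi)$. Consider the chain

$$g(\xi+z),\quad F^+(V,\xi+z),\quad F^+(V',\theta\xi),\quad g(\theta\xi),\quad g(\xi).$$

Square the four successive differences and integrate over $V$, $z$ and $\xi$. Each integral is $\lesssim\mathcal E$. For the first two, use Mecke's formula with (4.5) and (4.7). For the third, use (4.5), the invariance of the law under $\theta$, and $dV'=\alpha\,dV$. For the fourth, use (4.8).

By the Poisson Poincaré inequality, the mean conditional variance of $g$ with respect to the atoms located in $[0,1]$ is $\lesssim\mathcal E$. By (4.8), the corresponding variance for $[j,j+1]$ is $\lesssim(1+j^2)\mathcal E$.

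Let $\hat g$ be $g$ with the atoms in $|x|\le R+1$ integrated out. The Efron–Stein inequality [5] gives $\|\hat g-g\|^2\lesssim\mathcal E$. Define

$$f_*=\int_0^1\hat g\circ\theta_x\,dx .$$

Then $\|f_*-g\|^2\lesssim\mathcal E$, and both $\hat g$ and $f_*$ satisfy (4.8). Also

$$\operatorname{osc}f_*\le2\int_{-R}^{R+1}|\hat g\circ\theta_x-\hat g|\,dx,$$

so $\|\operatorname{osc}f_*\|^2\lesssim\mathcal E$. Combining the bound on $f_*-g$ with (4.3)–(4.5) gives

$$E[(f-f_*)^2;\,|V|\le W]\lesssim\mathcal E.\tag{4.9}$$

**Step 6: large $V$.** We claim that typically $|V(n)|\le W$ for some integer $n\in[0,K^2]$.

By (C) at integer times, we may assume that $Q$ changes by at most $4K$ over every interval of length $K$ starting in $[0,K^2]$. Call a collision *violent* if it involves a right atom with $v<-W$ or a left atom with $v>W$. By monotonicity of velocities, such an atom was fast at time $0$. So typically at most $\log T$ atoms have violent collisions in $[0,K^2]$.

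All violent collisions of one atom occur within time $K$ of its first. Otherwise the atom would force the tagged particle to move by $WK>4K$ in time $K$. Thus $[0,K^2]$ contains an interval of length $K+2$ without violent collisions.

In this interval each of the inequalities $V\le W$ and $V\ge-W$ persists once it holds. Each must hold within time $K$, by the displacement bound. This proves the claim.

For tame states and $n\le K^2$, the environment at time $n$ agrees with $\theta_{Q(n),n}\xi$ outside $|x|\le R$, and $|Q(n)|\le R$. Hence

$$|f_*\circ\Phi_n-f_*|\le(\operatorname{osc}f_*)\circ\theta_{0,n}+|f_*\circ\theta_{0,n}-f_*|.$$

It follows that $\|(f-f_*)\circ\Phi_n-(f-f_*)\|^2\lesssim\mathcal E$. By (4.9) and stationarity,

$$E[(f-f_*)^2;\,|V(n)|\le W]\lesssim\mathcal E.$$

Summing over $n\le K^2$ proves (4.2). Then (4.1) follows from (4.8) for $f_*$. ∎

## 5. Rare local events at a first encounter

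For $z=(x,v)$, let

$$\tau_z=\inf\{t\ge0:Q(t)=x+vt\}.$$

The tagged paths of $s$ and $s+z$ agree on $[0,\tau_z]$. Fix $v_0\in[T^{-1/2},T^{-1/3}]$, and put

$$J=[-3K,3K]\times[-K,K],\qquad J_0=J\cap\{|v|\le v_0\}.$$

Call an event *local* if it is determined by $V$ and the atoms in $|x|\le R$. We will apply the next estimate with time reversed, to atoms that have not been met for a long time.

**Proposition 5.1.** *For $z\in J_0$, every local event $\mathcal B$, and $3K\le Y\le\sqrt T$,*

$$E\big[1-e^{-\lambda\tau_z};\,\mathcal B\big]\lesssim v_0\big(Y^{-1}+YP(\mathcal B)\big).$$

*Proof.* By reflection, take $z=(x,b)$ with $x>0$. Use a marker of velocity $b$, with $y\in[-T,T)$. Write $\langle G\rangle=\int_{-T}^TEG(\cdot,y)\,dy$.

For $y>0$, let $\chi$ be the first time that $y+bt-Q(t)$ leaves $(0,T)$. For $y\le0$, let $\chi=0$. Put $H=1-e^{-\lambda\chi}$.

For $0\le t\le T$, considering the cases $\chi>t$ and $\chi\le t$ gives

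$$(H-H\circ\Phi_t)_+\le2\lambda t\,e^{-\lambda\chi}1_{y>0}.$$

The set of $y>0$ with $\chi\le r$ has length at most $2\sup_{[0,r]}|Q|+2|b|r$. So Lemma 2.2 gives $\langle e^{-\lambda\chi}1_{y>0}\rangle\le Cv_0T$. Since $\langle H-H\circ\Phi_t\rangle=0$, we obtain

$$\langle|H-H\circ\Phi_t|\rangle\le Ctv_0.\tag{5.1}$$

Let $h=\Pi H+T^{-20}$ and $f=\sqrt h$. We use the inequality $(\sqrt p-\sqrt q)^2\le p\log(p/q)-p+q$, stationarity, and Lemma 3.1(b). For $4K\le t\le5K$ they give

$$\langle(f\circ\Phi_t-f)^2\rangle\le\langle(h-h\circ\Phi_t)\log h\rangle=\langle(H-H\circ\Phi_t)\log h\rangle+o_*\lesssim v_0 .$$

Taking differences of two such times yields $T\mathcal E(f)\lesssim v_0$.

Let $I$ be the indicator of $Y\le y\le2Y$. Where $I=1$, we have $f\circ\theta_{2Y}=T^{-10}$. So Proposition 4.1 gives

$$\langle If^2\rangle\lesssim Y^2v_0,\qquad\langle(f-f_*)^2\rangle\lesssim v_0,\qquad\langle If_*^2\rangle\lesssim Y^2v_0.$$

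Now take $t=4R$. By (5.1) and Lemma 3.1(b),

$$\langle I1_{\mathcal B}H\rangle\le\langle I1_{\mathcal B}\,f^2\circ\Phi_t\rangle+Ctv_0+o_*\lesssim\langle I1_{\mathcal B}f_*^2\rangle+v_0 .$$

For each $y$, the function $f_*$ is independent of $\mathcal B$. So the right side is $\lesssim v_0(Y^2P(\mathcal B)+1)$.

Finally, let $y\in[Y,2Y]$. Since $y\ge x$, the marker cannot exit through $0$ before time $\tau_z$. On (C), it cannot exit through $T$ before time $cT^{4/3}$. Hence

$$Y\,E[1-e^{-\lambda\tau_z};\mathcal B]\le\langle I1_{\mathcal B}H\rangle+o_*.$$

This proves the proposition. ∎

## 6. Collisions with very slow atoms

In Sections 6 and 7 we assume (D). Put

$$\gamma=\frac1{7a_0},\qquad\kappa=(\log T)^\gamma,\qquad\ell=4K .$$

**Proposition 6.1.** *There are $c_1>0$ and local events $\mathcal B_z$, for $z\in J_0$, such that*

$$\int_{J_0}P(\mathcal B_z)\,d\mu\lesssim v_0e^{-c_1\kappa}.\tag{6.1}$$

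*Moreover, if $0\le G\le T$ and $G$ does not depend on the atoms in $Z\cap\{|x|\le R\}$, then*

$$\int_{J_0}E\big[G(\Phi_\ell(s+z));\,\tau_z<1,\ \mathcal B_z^c\big]\,d\mu\lesssim v_0T^{1/4}EG+o_*.\tag{6.2}$$

*Proof.* Let $m=2\kappa$. For $a=1,2$, let $\mathcal S_a$ be the set of states whose restriction to $|x|\le R$ has well-defined dynamics on $[0,\ell]$ with these two properties:

1. At most $\kappa^2$ atoms collide during $[0,m]$.
2. Some atom collides during $(1,m)$, does not collide during $[m,\ell]$, and at time $\ell$ has relative position greater than $K$ and velocity greater than $a$.

For tame states, the restriction does not change the collisions in $[0,\ell]$. Define $\mathcal B_z=\{s:s+z\notin\mathcal S_1\}$.

*Proof of (6.1).* We first show that $P(\mathcal S_2^c)\le Ce^{-c\kappa}$. By Lemma 2.2 and Poisson tail bounds, the following hold outside an event of that probability:

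- $s$ is tame, and $|Q(m+t)-Q(m)|<\kappa+|t|$ for all $t$;
- at most $\kappa^2$ initial atoms satisfy $|x|\le6\kappa+m|v|$;
- $\Phi_ms$ has an atom with $x\in[\kappa,2\kappa]$ and $v\ge3$.

The first two statements give property 1. The atom in the third is never hit after time $m$. Its relative position at time $\ell$ exceeds $2(\ell-m)>K$. Its backward free trajectory meets the tagged path within time $3\kappa/2$, so it collided during $(1,m)$. This gives property 2.

We transfer this estimate to very slow atoms by Galilean invariance. Add $w$, with $|w|\le1/R$, to $V$ and to the velocities of all atoms in $|x|\le R$. This preserves the collisions and relative positions in the restricted system. The density of the new law of $s$ with respect to $P$ has second moment

$$\exp\big(Mw^2+2R(e^{w^2}-1)\big)\le C.$$

By Cauchy–Schwarz,

$$P(\mathcal B_{(x,v)})\le C\,P\big(s+(x,v+w)\notin\mathcal S_2\big)^{1/2}.$$

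Average over $w$ and integrate over $x$. Cauchy–Schwarz and Mecke's formula give, for every $|v|\le v_0$,

$$\int_{-3K}^{3K}P(\mathcal B_{(x,v)})\,dx\lesssim E[\omega(J);\mathcal S_2^c]^{1/2}\lesssim e^{-c_1\kappa}.$$

This proves (6.1).

*Proof of (6.2).* Let $\mathcal A$ be the set of tame states in $\mathcal S_1$ in which an atom of initial speed at most $v_0$ collides before time $1$. By Mecke's formula, the left side of (6.2) is $\lesssim E[G\circ\Phi_\ell;\mathcal A]+o_*$.

Let $s\in\mathcal A$. Let $z'=(x',v')\in\Phi_ms$ be an atom with property 2, and put $s'=\Phi_ms-z'$. Then $|x'|\le R$. This atom does not collide during $[m,\ell]$ and ends in $Z\cap\{|x|\le R\}$. So

$$G(\Phi_\ell s)=G(\Phi_{\ell-m}s').$$

Consider the word of collisions from the first collision of the slow atom until time $m$. It contains $z'$, and by Lemma 2.1(b) its length is at most $\kappa^6$. Its linear form from Lemma 2.1(c), evaluated at the velocities at time $m$, has absolute value at most $v_0$. By tameness, its other letters are among the atoms of $s'$ in $|x|\le R$, and there are at most $K^6$ such atoms.

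For any state $s'$ with at most $K^6$ atoms in $|x|\le R$, consider all words of length at most $\kappa^6$ in these atoms and one additional atom of velocity $v'$. Require that the word contain the additional atom and have no equal neighbours. Let $\mathcal I(s')$ be the set of $v'$ for which one of the associated forms has absolute value at most $v_0$. For other states, put $\mathcal I(s')=\emptyset$.

By (D), the coefficient of $v'$ in each form is at least $\exp(-a_0\kappa^{6a_0})$ in absolute value. Since $\kappa^{6}\le\kappa^{6a_0}=(\log T)^{6/7}$, the Lebesgue measure of $\mathcal I(s')$ is at most

$$\kappa^6(K^6+1)^{\kappa^6}\cdot2v_0\exp(a_0\kappa^{6a_0})\le v_0T^{1/4}.$$

We have shown that

$$1_{\mathcal A}\,G(\Phi_\ell s)\le\sum_{z'\in\Phi_ms,\ |x'|\le R}1\{v'\in\mathcal I(\Phi_ms-z')\}\,G\big(\Phi_{\ell-m}(\Phi_ms-z')\big).$$

By stationarity and Mecke's formula, the right side has expectation at most $2Rv_0T^{1/4}EG$. ∎

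## 7. The resolvent estimate

Let $\mathcal F_t=\sigma(V(r):r\le t)$, and define

$$w_\lambda=E\Big[\int_0^\infty e^{-\lambda t}V(t)\,dt\ \Big|\ \mathcal F_0\Big].$$

**Proposition 7.1.** *For $\lambda=1/T$ small, $\sqrt\lambda\,\|w_\lambda\|\le C\exp(-c(\log T)^\gamma)$.*

*Proof.* Put $A_t=\sqrt\lambda\int_0^te^{-\lambda r}V(r)\,dr$. Then

$$A_\infty=A_t+e^{-\lambda t}A_\infty\circ\Phi_t.\tag{7.1}$$

On (C), integration by parts with $a=\sqrt{K/T}$ gives $|A_\infty|\le2\sqrt K$. Let $U=(-K)\vee(A_{TK}\wedge K)$. Then $U-A_\infty$ is negligible in $L^4$, and $EU=0$ by reflection. By Lemma 3.1(a), with $G=E[U\mid\mathcal F_0]$,

$$\sqrt\lambda\,\|w_\lambda\|\le\|\Pi_\Sigma U\|+o_*.\tag{7.2}$$

Put $u=\Pi U$, so that $\Pi_\Sigma U=\Pi_\Sigma u$.

**Step 1: $u$ is almost invariant.** By stationarity and Lemma 2.2,

$$\int_0^\infty e^{-\lambda t}E[V(0)V(t)]\,dt=\frac{\lambda^2}2\int_0^\infty e^{-\lambda t}EQ(t)^2\,dt=O(1).$$

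The covariance of $V$ is bounded. Hence, for $0\le r\le t\le5K$,

$$E[V(r)\,A_\infty\circ\Phi_t]=\sqrt\lambda\,e^{\lambda(t-r)}\int_{t-r}^\infty e^{-\lambda\rho}E[V(0)V(\rho)]\,d\rho=O(K\sqrt\lambda).$$

So $|E[A_t\cdot A_\infty\circ\Phi_t]|\lesssim\lambda$. Also $\|A_t\|^2\lesssim\lambda$.

Let $4K\le t\le5K$ and $d=\|u\circ\Phi_t-u\|$. Using (7.1), and Lemma 3.1(b) first with $G=u$ and then with $G$ a truncation of $A_t$,

$$\begin{aligned}
\tfrac12d^2&=E[u\,(U-U\circ\Phi_t)]+o_*\\
&=E[uA_t]+O(\lambda K^3)\\
&\le d\,\|A_t\|+E[A_t\cdot A_\infty\circ\Phi_t]+O(\lambda K^3).
\end{aligned}$$

Thus $d^2\lesssim\lambda$. Taking differences of two such times gives $\mathcal E(u)\lesssim\lambda$.

Let $u_*$ be given by Proposition 4.1, and put $\eta=|u-u_*|$. Then

$$\|\eta\|^2+\|\operatorname{osc}u_*\|^2\lesssim\lambda.\tag{7.3}$$

Since $u_*$ is independent of $V$, we have $\operatorname{Var}E[u\mid V]\le\|\eta\|^2$. The Poisson Poincaré inequality and Jensen's inequality therefore give

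$$\|\Pi_\Sigma u\|^2\le\|\eta\|^2+\int_\Sigma E(D_zu)^2\,d\mu.\tag{7.4}$$

**Step 2: following an added atom to its first collision.** For $z\in\Sigma$ we have $D_zu=\Pi D_zU$, and $D_zU=0$ unless $\tau_z\le TK$. By Lemma 2.2, the atoms with $|x|>T^2$ contribute negligibly to (7.4). Let $\Sigma'=\Sigma\cap\{|x|\le T^2\}$.

For a function $F$, define

$$X_F(s,z)=\sum_{0\le n\le TK}1\{\lfloor\tau_z\rfloor=n\}\,e^{-\lambda(n+\ell)}\big[F(\Phi_{n+\ell}(s+z))-F(\Phi_{n+\ell}s)\big].$$

If $\lfloor\tau_z\rfloor=n$, the two tagged paths agree until time $n$. Typically both have speed at most $K$ during $[n,n+\ell]$. So (7.1) gives

$$|D_zU-X_U|\le2K\ell\sqrt\lambda\sum_{n\le TK}1\{\lfloor\tau_z\rfloor=n\}e^{-\lambda n},$$

up to an error that is negligible in $L^2(P\otimes\mu|_{\Sigma'})$.

We claim that $\Pi(X_U-X_u)$ is also negligible in this space. It is bounded by $4K$, so it suffices to test it against its sign $\psi(s,z)$. This sign does not depend on the atoms in $\mathrm{Out}\cup Z$. By Mecke's formula, the $n$th term of the resulting integral is $e^{-\lambda(n+\ell)}E[G_n\cdot(U-u)\circ\Phi_{n+\ell}]$, where

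$$G_n(s)=\sum_{z\in\omega\cap\Sigma'}\psi(s-z,z)1\{\lfloor\tau_z\rfloor=n\}-\int_{\Sigma'}\psi(s,z)1\{\lfloor\tau_z\rfloor=n\}\,d\mu .$$

Here we used that adding or removing $z$ does not change $\tau_z$. The function $G_n$ depends only on the path up to time $n+1$ and the initial atoms outside $Z$. Truncating it at $T^3$ has a negligible effect. So Lemma 3.1(b) proves the claim.

Put $\Delta(s,z)=u(\Phi_\ell(s+z))-u(\Phi_\ell s)$ and $z_n=(x+vn-Q(n),v)$. By Jensen's inequality,

$$\int_\Sigma E(D_zu)^2d\mu\lesssim\sum_{n\le TK}e^{-\lambda n}\int_{\Sigma'}E\big[\Delta(\Phi_ns,z_n)^2+\lambda;\ \lfloor\tau_z\rfloor=n\big]\,d\mu+o_*.$$

For $z\in\Sigma$ with $|v|>v_0$, apply (C) with $a=(|v|\wedge1)/2$. It shows that $\tau_z\le6K/v_0^2$ or $\tau_z=\infty$. For these atoms we may therefore restrict the sum to $n\le6K/v_0^2$.

The map $(s,z)\mapsto(\Phi_ns,z_n)$ preserves $P\otimes\mu$. It sends $\{\lfloor\tau_z\rfloor=n\}$ to $\{\tau_z<1,\ \tau_z^->n\}$, where

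$$\tau_z^-=\inf\{t\ge0:Q(-t)=x-vt\}.$$

By (C) and Lemma 2.2, the set $\{\tau_z<1,\ z\notin J\}$ has negligible measure. Summing over $n$, we obtain

$$\int_\Sigma E(D_zu)^2d\mu\lesssim\int_JE\big[N\cdot(\Delta^2+\lambda);\ \tau_z<1\big]\,d\mu+o_*,\tag{7.5}$$

where

$$N=\begin{cases}v_0^{-2},&|v|>v_0,\\ 1+T(1-e^{-\lambda\tau_z^-}),&|v|\le v_0.\end{cases}$$

**Step 3: estimating (7.5).** Suppose $s$ and $s+z$ are tame. At time $\ell$, after a shift of size at most $R$, their environments agree outside $|x|\le R$. Hence

$$|\Delta(s,z)|\le\eta(\Phi_\ell(s+z))+(\eta+\operatorname{osc}u_*)(\Phi_\ell s).\tag{7.6}$$

By (7.3) and Mecke's formula, the contribution of $J\setminus J_0$ to (7.5) is $\lesssim\lambda v_0^{-2}$.

On $J_0$ we have $N\le2T$ and $\mu(J_0)\lesssim v_0$. So the term $\lambda$ in (7.5) and the second term in (7.6) contribute $\lesssim v_0$.

It remains to treat the first term in (7.6) on $J_0$. The function $\eta^2$ does not depend on the atoms in $Z\cap\{|x|\le R\}$. By (6.2), its contribution on $\mathcal B_z^c$ is

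$$\lesssim T\cdot v_0T^{1/4}\lambda=v_0T^{1/4}.$$

On $\mathcal B_z$, use $\eta\le2K$, Proposition 5.1 with time reversed, and (6.1). The contribution is

$$\lesssim\int_{J_0}E[N;\mathcal B_z]\,d\mu\lesssim v_0+Tv_0^2\big(Y^{-1}+Ye^{-c_1\kappa}\big).$$

Choose

$$L=e^{c_1\kappa/8},\qquad v_0=LT^{-1/2},\qquad Y=L^4 .$$

These choices are allowed for large $T$, because $L$ grows faster than every power of $K$ and more slowly than every power of $T$. Every contribution is then $\lesssim L^{-2}$. By (7.2) and (7.4), $\lambda\|w_\lambda\|^2\lesssim L^{-2}$, which proves the proposition. ∎

## 8. Proofs of the theorems

**Proof of Theorem 2.** This proof does not use (D).

The tagged path determines the state. Indeed, $Q(t)/t\to0$ as $t\to\pm\infty$ by Lemma 2.2, so almost surely every atom collides at some time. Each jump of $V$ determines the incoming and outgoing lines of the atom involved. The atoms at time $0$ are given by the incoming lines at times $t>0$, and the outgoing lines at times $t<0$, that do not meet the path strictly between $0$ and $t$.

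Let $F$ be invariant, with $|F|\le1$. Approximate $F$ by functions of the velocity on bounded time intervals, and shift these intervals forward. This shows that $F$ is almost surely a function of the future path.

Put $f=\Pi F$. By Lemma 3.1(b), for $4K\le t\le5K$,

$$\|f\circ\Phi_t-f\|^2=2E[f\,(F-F\circ\Phi_t)]+o_*=o_*.$$

Proposition 4.1 gives $\|f-f_*\|\to0$ as $T\to\infty$. Also $\|f-F\|\to0$, since $\Pi$ retains $V$ and all atoms in $|x|\le K$.

Thus $F$ is a limit of functions of the atoms in $|x|>R$, with $R\to\infty$. By Kolmogorov's zero–one law, $F$ is constant. ∎

**Proof of Theorem 1.** By the definition of $w_\lambda$, the process

$$\mathcal M^\lambda_t=Q(t)+w_\lambda\circ\Phi_t-w_\lambda-\lambda\int_0^tw_\lambda\circ\Phi_r\,dr$$

is a square-integrable $(\mathcal F_t)$-martingale with stationary increments. With $\varepsilon(\lambda)=\sqrt\lambda\,\|w_\lambda\|$, we have

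$$\|Q(n)-\mathcal M_n^\lambda\|\le(2+\lambda n)\lambda^{-1/2}\varepsilon(\lambda).\tag{8.1}$$

Take $\lambda=2^{-j}$ and $n=2^j$. By orthogonality of martingale increments,

$$\|\mathcal M_1^\lambda-\mathcal M_1^{\lambda/2}\|=n^{-1/2}\|\mathcal M_n^\lambda-\mathcal M_n^{\lambda/2}\|\le4\varepsilon(\lambda)+4\varepsilon(\lambda/2).$$

By Proposition 7.1 this is at most $Ce^{-cj^\gamma}$, which is summable in $j$. Hence these martingales converge in $L^2$, at integer times, to a martingale $\mathcal M_n$ with stationary increments. Applying (8.1) with dyadic $\lambda$ comparable to $1/n$ gives

$$\|Q(n)-\mathcal M_n\|\le C\sqrt n\,e^{-c(\log n)^\gamma}.\tag{8.2}$$

This proves the variance asymptotics, with $\sigma_M^2=E\mathcal M_1^2$. The bounds on $\sigma_M^2$ follow from (1.1).

The increments of $\mathcal M$ are the time shifts of $\mathcal M_1$. To apply the martingale limit theorem, we check that their empirical variance has a deterministic limit. Theorem 2 implies that $\Phi_h$ is ergodic for all but countably many $h>0$, since the flow has at most countably many eigenfrequencies. Fix such an $h$. For every $t\ge0$,

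$$\|\mathcal M^\lambda_t-\mathcal M^{\lambda'}_t\|^2=t\,\|\mathcal M^\lambda_1-\mathcal M^{\lambda'}_1\|^2.$$

So the limit $\mathcal M_t$ exists for all $t\ge0$, and (8.2) holds at all large real times. The martingale $(\mathcal M_{nh})_{n\ge0}$ has stationary ergodic increments of variance $h\sigma_M^2$.

By the Billingsley–Ibragimov theorem [2, Theorem 23.1], a square-integrable martingale with stationary ergodic increments converges under diffusive scaling to Brownian motion. With (8.2), this gives convergence of the finite-dimensional distributions of $T^{-1/2}Q(T\,\cdot)$.

Finally, $E|Q(t)-Q(r)|^4\le C|t-r|^2$. For $|t-r|\ge1$ this follows from Lemma 2.2, and for $|t-r|\le1$ from $EV^4<\infty$. Kolmogorov's criterion gives tightness in $C[0,\infty)$. ∎
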